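\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bra}[1]{\langle #1\rangle}
\newcommand{\Tr}{\mathop{\rm Tr}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\fin}{\hspace*{\fill}\rule{2mm}{2mm}\medskip}
\newcommand{\step}[1]{\bigskip\noindent{\bf #1}\par\nobreak\smallskip}
\begin{document}

\begin{center}
{\Large\bf THE DYNAMICAL EXPONENT OF THE RANDOM QUANTUM ISING FERROMAGNET IN ITS GRIFFITHS PHASE.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract.}
{\small We prove that the Ising ferromagnet in a random transverse field on $\Z^d$ has a dynamical exponent $z\in(0,\infty)$ in its paramagnetic phase, for every $d$. The spectral gap in a box of side $L$ is almost surely $L^{-z+o(1)}$, the averaged autocorrelation is $t^{-d/z+o(1)}$, and the magnetization in a small field $h$ is $h^{\min(1,d/z)+o(1)}$. The phase is defined by the stretched exponential decay of the averaged influence of the boundary, and we show that it contains all weak couplings. Our assumptions on the disorder include the standard uniform distributions.}

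\medskip
Quantum Ising model. Griffiths--McCoy singularities. Large deviations.

\section{Introduction.}

This paper is about the low energy behavior of the Hamiltonian
\begin{equation}\label{ham}
H_U=-\lambda\sum_{\{x,y\}\in U}J_{xy}\,\sigma^{(3)}_x\sigma^{(3)}_y-\sum_{x\in U}\Gamma_x\,\sigma^{(1)}_x ,
\end{equation}
where $U$ is a finite subgraph of $\Z^d$, the $\sigma^{(i)}$ are Pauli matrices, $\lambda>0$, and the couplings $J\geq0$ and the fields $\Gamma>0$ are independent random variables.

Model (\ref{ham}) is the basic example of a quantum Griffiths phase, a notion which goes back to \cite{griffiths,mccoy}. A region of volume $V$ which is locally ordered occurs with probability $e^{-cV}$, and its gap is $e^{-c'V}$. One therefore expects power laws away from the critical point. The prediction is that a single exponent $z=z(\lambda)$ gives the gap in a box of side $L$, the averaged autocorrelation in imaginary time, and the magnetization:
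\begin{equation}\label{pred}
\Delta_L\approx L^{-z},\qquad {\cal C}(t)\approx t^{-d/z},\qquad {\cal M}(h)\approx h^{\min(1,d/z)} .
\end{equation}
See \cite{thill-huse} and the review \cite{vojta}.

For $d=1$ the model reduces to free fermions. The exponent is then given by $\E[(\lambda J/\Gamma)^{1/z}]=1$ \cite{fisher,igloi-rieger}, and explicit bounds on the gap are available \cite{juhasz}. For $d\geq2$ there is no such reduction, and (\ref{pred}) is supported by simulations and by approximate renormalization \cite{rieger-kawashima,mmhf,kovacs-igloi}. The closest rigorous results are those of \cite{ckp,klein,akn}, surveyed in \cite{mavi}. They give conditions for the presence or absence of long range order, and bounds on correlations for almost every environment when $\lambda$ is small. Rare regions are also used in \cite{movassagh} to show that generic random local Hamiltonians are gapless. To our knowledge, none of the exponents in (\ref{pred}) had been shown to exist for $d\geq2$, even at weak coupling.

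We prove that the three exponents exist in every dimension, and that they are related as in (\ref{pred}). The main point is a large deviations estimate: the probability that a box of side polynomial in $n$ has a gap below $e^{-n}$ is $e^{-\kappa n+o(n)}$. Once this is known, we can argue as for the bottom of the spectrum of a random Schr\"odinger operator \cite{sznitman}. The gap of a large box is governed by its best small box, and every local environment of probability much larger than $L^{-d}$ is present somewhere. This gives $z=d/\kappa$.

To obtain $\kappa$, one would like to join $r$ regions of gap $e^{-n}$ into one of gap $e^{-rn}$, as one concatenates lattice animals. The difficulty is that the optimal region has no known shape. It may be ramified, with ordered parts interacting through long corridors of weakly magnetized sites. Joining two regions at such sites is useless, and building a connection between their ordered parts may cost $e^{-cn}$.

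The upper bound deals with this by cutting the region. A correlation inequality produces a time scale $e^\rho$ at which only $2^k$ states are slow, with $k\rho=o(n)$. We deduce that, in the random-cluster representation, all long clusters are attached to $k$ fixed sites, which we call pins. The region is then split into at most $k$ disjoint pieces whose extreme points are well connected to the pins. For the lower bound, we put independent copies of the pieces in a row and lower the field at the pins, which costs $e^{-o(n)}$ per copy. The two bounds together are an approximate subadditivity.

Section \ref{results} contains the statements and the tools. The upper and lower bounds are proved in Sections \ref{upper} and \ref{lower}. Section \ref{properties} gives a finite volume criterion for the paramagnetic phase, and an explicit bound on $z$.

We end with two remarks on the scope of the result. We treat an interval $0<\lambda<\lambda_*$, defined by the decay condition (P) below. One expects $\lambda_*$ to be the threshold of long range order, but we do not prove this. We also use that the fields can be arbitrarily small, so that laws of $\Gamma$ supported away from $0$ are not covered.

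\section{Notations and results.}\label{results}

Let $|x|$ be the supremum norm, $B(x,R)=\{y\in\Z^d:|y-x|\leq R\}$ and $B_R=B(0,R)$. A set of sites is identified with the subgraph it induces, and $|U|$ is the number of sites of $U$. We write $\sigma_x$ for $\sigma_x^{(3)}$, and work in the basis of spin configurations. The constant configurations are denoted by $+$ and $-$, and $\one$ is the vector with all entries equal to $1$.

Let $E_U$, $\psi_U$ and $\Delta_U$ be the lowest eigenvalue, the positive normalized ground state and the spectral gap of $H_U$. Set $K_t=e^{-t(H_U-E_U)}$ and
\[
\bra{\sigma_x(s)\sigma_y(t)}_U=(\psi_U,\sigma_xK_{|t-s|}\sigma_y\psi_U),\qquad
\chi^U_{xy}=\int_\R\bra{\sigma_x(0)\sigma_y(t)}_U\,dt .
\]
These quantities are at most $e^{-\Delta_U|t-s|}$ and $2/\Delta_U$. The letters $c,C$ denote positive constants which may change from line to line.

\subsection{The random environment.}

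The environment $\omega=(J,\Gamma)$ consists of two independent i.i.d.\ families, indexed by the edges and by the sites of $\Z^d$. Its law is $\PP$, and $F(t)=\PP[\Gamma_0\leq t]$. We always assume:
\begin{itemize}
\item[(H)] $0\leq J\leq1$, $\PP[J>0]>0$ and $0<\Gamma\leq1$. For some $a,b>0$, the function $F(t)/t^a$ is nonincreasing on $(0,\infty)$, and $F(t)\leq Ct^b$.
\end{itemize}
For instance $\Gamma$ may be uniform on $(0,1)$, with $a=b=1$, and $J$ may be constant, uniform or Bernoulli.

Let $m_x(R)$ be the ground state expectation of $\sigma_x$ in $B(x,R)$, when the spins outside this box are frozen to $+1$. We say that $\lambda$ is in the paramagnetic phase if:
\begin{itemize}
\item[(P)] There are $C$ and $\alpha\in(0,1]$ such that $\E[m_0(R)]\leq Ce^{-R^\alpha}$ for all $R$.
\end{itemize}
This is a weak way of saying that the averaged correlation length is finite.

\subsection{The dynamical exponent.}

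Define
\begin{equation}\label{kappa}
\kappa=\sup\Big\{s\geq0:\ \sup_{L\geq1}L^{-d}\,\E[\Delta_{B_L}^{-s}]<\infty\Big\},\qquad z=d/\kappa .
\end{equation}

\begin{theo}\label{main}
Let $d\geq1$, and assume (H) and (P). Then $0<\kappa\leq a$, and for every integer $A\geq2/\alpha$,
\begin{equation}\label{ld}
\lim_{n\to\infty}\frac1n\log\PP\big[\Delta_{B_{n^A}}\leq e^{-n}\big]=-\kappa .
\end{equation}
Moreover, $\PP$-almost surely,
\begin{equation}\label{as}
\lim_{L\to\infty}\frac{\log\Delta_{B_L}}{\log L}=-z .
\end{equation}
\end{theo}

Let ${\cal C}(t)=\lim_L\E\bra{\sigma_0(0)\sigma_0(t)}_{B_L}$. Let ${\cal M}(h)$ be the limit in $L$ of the averaged expectation of $\sigma_0$ in the ground state of $H_{B_L}-h\sum_x\sigma_x$. Both limits are monotone.

\begin{cor}\label{cor}
Under (H) and (P),
\[
\lim_{t\to\infty}\frac{\log{\cal C}(t)}{\log t}=-\frac dz,\qquad
\lim_{h\downarrow0}\frac{\log{\cal M}(h)}{\log h}=\min\Big(1,\frac dz\Big).
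\]
\end{cor}

The last statement describes the range of (P), and bounds the exponent.

\begin{prop}\label{phase}
Assume (H).
\begin{enumerate}
\item There is $\lambda_*\in(0,\infty]$ such that (P) holds if and only if $\lambda<\lambda_*$.
\item For $\lambda<\lambda_*$, one has $\E[(\lambda J/\Gamma)^\kappa]\leq1$. In particular, if $\Gamma$ is uniform on $(0,1)$, then $z>d$ and ${\cal M}(h)/h\to\infty$ as $h\downarrow0$, for all $\lambda\in(0,\lambda_*)$.
\end{enumerate}
\end{prop}

\subsection{The random-cluster representation.}

We recall standard facts from \cite{ckp,akn,bg}. Let $I$ be a compact interval. In the slab $U\times I$, put Poisson cuts of rate $\Gamma_x$ on each line $\{x\}\times I$, and Poisson bridges of rate $2\lambda J_{xy}$ between neighboring lines. Paths follow lines and bridges, in both time directions, and do not cross cuts. A boundary condition $\beta$ is a partition of the ends $U\times\partial I$, whose classes are wired together.

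The measure $\phi^\beta_{U,I}$ has a density proportional to $2^{\#{\rm clusters}}$ with respect to the Poisson law. We write $\beta=0$ for the free condition and $\beta=1$ for the fully wired one. The limit $I\uparrow\R$ is denoted by $\phi_U$. Connection events never use the wiring. Configurations increase when bridges are added or cuts are removed, and environments increase when $J$ increases or $\Gamma$ decreases.
\begin{itemize}
\item These measures satisfy the FKG inequality. They increase stochastically with $\beta$ and with $\omega$. Free measures increase with the domain. All of them lie between the Poisson laws of rates $(2\Gamma,\lambda J)$ and $(\Gamma,2\lambda J)$.
\item Given the configuration outside a region, the law inside is the measure with the induced boundary condition. In particular, any of these measures dominates the product of the free measures on disjoint regions. Given the clusters of a set of points, the rest of a free configuration has the free law on the complement of these clusters.
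\item If the clusters receive independent uniform signs, one gets a spin path $\sigma(\cdot)$ with transfer operator $K_t$. The boundary vectors are $\one$ for $\phi^0$ and $\psi_U$ for $\phi_U$. They are $+$ for $\phi^1$, when the wired cluster receives the sign $+$. Thus $\bra{\sigma_x(s)\sigma_y(t)}_U=\phi_U[(x,s)\leftrightarrow(y,t)]$.
\end{itemize}
By Trotter's formula, the spin path is a limit of classical Ising ferromagnets. Hence the Griffiths, FKG and GHS inequalities hold, and the kernel $K_t(\sigma,\sigma')$ is log-supermodular in $(\sigma,\sigma')$. We also have the Simon--Lieb inequality \cite{lieb}. If $S$ is an induced subgraph of $U$ containing $x$, then
\begin{align}
\bra{\sigma_x(0)\sigma_y(t)}_U\leq{}&\bra{\sigma_x(0)\sigma_y(t)}_S\,1_{y\in S}\nonumber\\
&+\sum_{u\in S,\,v\in U\setminus S}\lambda J_{uv}\int_\R\bra{\sigma_x(0)\sigma_u(s)}_S\bra{\sigma_v(s)\sigma_y(t)}_U\,ds .\label{SL}
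\end{align}

For any function $f$ of the spins, $C_f\sum_x\sigma_x\pm f$ are increasing when $C_f$ is large. By FKG, the autocovariance of $f$ is then at most $C_f^2\sum_{x,y}\bra{\sigma_x(0)\sigma_y(t)}_U$. So $\Delta_U$ is the exponential rate of decay of this sum, and it decreases when $U$ or $\omega$ increases.

The cost of separating the past from the future is
\[
G_U(t)=-\log\phi^1_{U,[0,t]}\big[U\times\{0\}\nleftrightarrow U\times\{t\}\big]=\log\frac{K_t(+,+)}{K_t(+,-)} .
\]
It is nonnegative, nonincreasing in $t$, and increasing in $\omega$.

\begin{lem}\label{two}
For all $t>0$,
\[
e^{-G_U(t)}\leq t\Delta_U,\qquad G_U(t)-G_U(2t)\geq\log\Tr K_t .
\]
\end{lem}

\pf By comparison with wired slabs, a connection across a time $jt$ has probability at most $(1-e^{-G_U(t)})^j$. Hence $e^{-t\Delta_U}\leq1-e^{-G_U(t)}$, which gives the first bound.

Log-supermodularity, applied to the pairs $(+,-)$ and $(\sigma,\sigma)$, yields
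\[
K_t(+,-)K_t(\sigma,\sigma)\leq K_t(+,\sigma)K_t(\sigma,-).
\]
Summing over $\sigma$, we get $K_t(+,-)\Tr K_t\leq K_{2t}(+,-)$. It remains to note that $K_{2t}(+,+)\leq K_t(+,+)$. \fin

The next lemma gives the price of lowering some fields.

\begin{lem}\label{tilt}
Let $s_x\in(0,1]$, with $s_x=1$ for all but finitely many $x$. For any increasing set ${\cal A}$ of environments,
\[
\PP[\omega\in{\cal A}]\geq\PP\big[(J,(s_x\Gamma_x)_x)\in{\cal A}\big]\prod_xs_x^a .
\]
\end{lem}

\pf Change one coordinate at a time. The sections of ${\cal A}$ in $\Gamma_x$ are intervals starting from $0$, and $F(t)\geq s^aF(t/s)$ by (H). \fin

\section{Proof of the upper bound.}\label{upper}

In Sections \ref{upper} and \ref{lower}, we assume (P) and fix $A\geq2/\alpha$. For a large real number $n$, set
\[
\Lambda=B_{n^A},\quad N=|\Lambda|,\quad M=e^{\sqrt n},\quad \eta=1/N,\quad \delta=\delta_n=(\log\log n)^{-1/2},
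\]
and $p(n)=\PP[\Delta_\Lambda\leq e^{-n}]$. Since $\Delta_\Lambda\leq2\Gamma_0$,
\begin{equation}\label{trivial}
p(n)\geq2^{-a}e^{-an} .
\end{equation}
Our goal is Proposition \ref{pieces}, which bounds $p(n)$ by the probability of finding a few pieces that can later be joined. All the error terms below are uniform in the environments considered.

\step{Step 1. Exponential tails for $G$.}

Let $w_x=4d\lambda+2\log(4/\Gamma_x)$. These variables are i.i.d., and have an exponential moment by (H). For $t\geq1$, let $\mu_x(t)$ be the $\phi^1_{U,[-t,t]}$-probability that $(x,0)$ is connected to an end of the slab.

With probability at least $e^{-w_x}$, the line of $x$ is cut in $[-\frac12,0]$ and in $[0,\frac12]$, and carries no bridge in $[-\frac12,\frac12]$. Hence $1-\mu_x\geq e^{-w_x}$, and FKG gives
\begin{equation}\label{Gsum}
G_U(2t)\leq-\sum_{x\in U}\log(1-\mu_x(t))\leq2\sum_{x\in U}w_x\mu_x(t) .
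\end{equation}
Set $t_R=\exp(R^{d+2})$. For $R$ large,
\begin{equation}\label{local}
\max_{B(x,R)}w\leq R\ \mbox{ and }\ t\geq t_R\quad\Longrightarrow\quad\mu_x(t)\leq m_x(R)+e^{-R} .
\end{equation}
Indeed, compare with the fully wired cylinder $B(x,R)\times[-t_R,t_R]$. Call a unit time interval blocking if it contains no bridge and a cut on each line. This has conditional probability at least $e^{-R(2R+1)^d}$. So, up to a probability $e^{-R}$, there is a blocking interval on each side of time $0$. Between the two outermost ones, the measure is free in time and wired in space, and it connects $(x,0)$ to the lateral boundary with probability at most $m_x(R)$. This proves (\ref{local}). Note that (\ref{Gsum}) and (\ref{local}) do not use (P).

\begin{lem}\label{tail}
For all $A',c_1>0$ there is $c_2$ such that, for $n$ large and $|U|\leq n^{A'}$,
\[
\PP[G_U(e^{\sqrt n})>c_2n]\leq e^{-c_1n} .
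\]
\end{lem}

\pf Let $r_0$ be a large integer, and $r_i=r_0^{2^i}$. Let $i_*$ be the last index with $r_i\leq n^{1/(2d+6)}$, so that $t_{r_{i_*}}\leq M/2$. Take nested partitions of $\Z^d$ into $i$-cubes of side $r_i$.

An $i$-cube is good if each of its sites satisfies $\max_{B(x,r_i)}w\leq r_i$ and $m_x(r_i)\leq e^{-r_i^\alpha/2}$. By (P), it is bad with probability at most $e^{-r_i^\alpha/4}$. The $i$-cubes split into $4^d$ families within which these events are independent. By (\ref{local}), the sites of a good $i$-cube satisfy $w_x\mu_x(M/2)\leq e^{-r_i^\alpha/4}$.

A cube meeting $U$ is active if it is bad, together with all its ancestors up to level $i_*$. Let $v_i=\lceil nr_i^{-\alpha/2}\rceil$. The number of ways of choosing at most $v_j$ cubes at each level $j\geq i$, each inside a chosen cube of the next level, is at most
\[
\exp\Big(Cv_{i_*}\log n+C\sum_{j<i_*}v_j\log r_j\Big)\leq e^{n},
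\]
when $r_0$ and $n$ are large. Suppose that some level $i$ has at least $v_i$ active cubes, and consider the highest such level. We see that this event has probability at most
\[
\sum_i\exp\big(n-4^{-d-1}nr_i^{\alpha/2}\big)\leq\tfrac12e^{-c_1n},
\]
when $r_0$ is large.

Outside this event, the active $0$-cubes form one of at most $e^n$ given sets of at most $Cn$ sites. By the exponential Chebyshev inequality, the sum of $w$ over each of these sets is at most $C'n$, up to a probability $\frac12e^{-c_1n}$. Any other site of $U$ lies in a good $i$-cube which is either at the top level or has an active parent. These sites contribute to the sum in (\ref{Gsum}) at most
\[
|U|e^{-r_{i_*}^\alpha/4}+\sum_{i<i_*}v_{i+1}r_{i+1}^de^{-r_i^\alpha/4}\leq Cn .
\]
\fin

Apply the lemma with $c_1=1$, and with $n/(2c_2)$ in place of $n$. Together with the first bound of Lemma \ref{two}, it gives
\begin{equation}\label{rough}
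p(n)\leq e^{-cn} .
\end{equation}

\step{Step 2. Choice of a time scale.}

For $0\leq u\leq\eta$, let $\omega^u=(e^uJ,e^{-u}\Gamma)$. A superscript $u$ indicates that a quantity is computed in $\omega^u$. Note that
\begin{equation}\label{scaling}
H_U(\omega^u)=e^uH_U(J,e^{-2u}\Gamma) .
\end{equation}
Hence $\Delta^u_\Lambda\leq2\Delta_\Lambda$. Also, by Lemma \ref{tilt}, the tail of $G^\eta_\Lambda(M)$ is at most $e^{2a}$ times that of $G_\Lambda(M)$. By Lemma \ref{tail} and (\ref{trivial}), we can thus fix $c_2$ so that the event
\[
{\cal A}_n=\{\Delta_\Lambda\leq e^{-n},\ G^\eta_\Lambda(M)\leq c_2n\}
\]
has probability at least $p(n)/2$. Until Proposition \ref{pieces}, we fix $\omega\in{\cal A}_n$.

\begin{lem}\label{window}
There are $u\in[0,\eta]$, an integer $D\geq1$, and a time $t=e^\rho$ which is an integer power of $M$, with the following properties. Set $k=\lceil\log_2D\rceil+1$, $\tau=Mt$, $W=[-t,t]$ and $I=[-\tau,\tau]$. Then, in the environment $\omega^u$:
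\begin{enumerate}
\item $\rho\geq n/\log n$, $\ k\rho\leq C\delta^2n$ and $D=n^{o(1)}$.
\item $H_\Lambda-E_\Lambda$ has at most $D$ eigenvalues in $[0,M^{-5}/t]$, counted with multiplicity. All the others are at least $M^5/t$.
\item For every $\beta$, there is a monotone coupling of $\phi^0_{\Lambda,I}$ and $\phi^\beta_{\Lambda,I}$ in which the configurations agree on $\Lambda\times W$ with probability $1-o(1)$.
\end{enumerate}
\end{lem}

\pf We first choose $u$, by a finite volume form of the convexity argument of \cite{lml}. In a slab of height $s$, the ratio of the wired to the free partition function lies in $[4^{-N},1]$. Its logarithmic derivative in $u$ is the difference $e_u(s)$ between the wired and free expectations of $\#{\rm bridges}-\#{\rm cuts}$. This is the mean number of discrepancies in a monotone coupling. Since $\int_0^\eta e_u(s)\,du\leq2N$, we can fix $u$ such that $e_u(M^j)\leq2nN^2$ for all integers $1\leq j\leq n$.

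Now let $S(x)=\log\Tr K_{e^x}$, which is nonnegative and nonincreasing. Summing the second bound of Lemma \ref{two} over the times $2^iM$ gives
\[
\int_{\sqrt n}^\infty S(x)\,dx\leq c_2n .
\]
The measure $dx/x$ of the interval $[n(\log n)^{-2/3},n(\log n)^{-1/3}]$ is $\delta^{-2}/3$. This interval therefore contains a point $x$ with $xS(x)\leq3c_2\delta^2n$. There are at most $D=\lfloor e^{1+S(x)}\rfloor=n^{o(1)}$ eigenvalues in $[0,e^{-x}]$.

Consider the $D+1$ disjoint intervals $(M^{-j-5},M^{-j+5})$, where $j=\lceil x/\sqrt n\rceil+5+10i$ and $0\leq i\leq D$. One of them contains no eigenvalue, and we take $t=M^j$. Then $x\leq\rho\leq2x$, and points 1 and 2 follow.

A slab of height $\tau$ contains at least $M/3$ disjoint windows of length $2t$. In one of them, the mean number of discrepancies is at most $6nN^2/M$. Enlarge the slab to the one of height $2\tau$ centered on this window. The free measure increases and the wired measure decreases, so the bound persists. This proves point 3 for $\beta=1$, hence for all $\beta$. \fin

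In Steps 3 and 4, all the measures are taken in the environment $\omega^u$.

\step{Step 3. Long clusters are attached to a few sites.}

For a cluster $X$ in $\Lambda\times I$, let $\ell^X_y$ be the length of $X\cap(\{y\}\times W)$, divided by $2t$. Call $X$ heavy if $\sum_y\ell^X_y\geq\frac12$.

\begin{lem}\label{heavy}
With $\phi^0_{\Lambda,I}$-probability $1-o(1)$, there are at most $4D^2$ heavy clusters, and there is a set $T$ of $k$ sites such that each of them meets $T\times W$.
\end{lem}

\pf For $h\in[0,1]^\Lambda$, let $V=\sum_yh_y\sigma_y$ and $Y_h=\frac1{2t}\int_WV(\sigma(s))\,ds$. We first show that $Y_h$ takes essentially $D$ values.

Let $\Pi$ be the spectral projection of $H_\Lambda-E_\Lambda$ on $[0,M^{-5}/t]$. Let $\Sigma_h$ be the spectrum of $\tilde V=\Pi V\Pi$ on the range of $\Pi$. By Lemma \ref{window}, $\|K_s-\Pi\|\leq2M^{-4}$ for $t/M\leq s\leq2\tau$. For the same $s$,
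\[
\|K_s\one-\Pi\one\|\leq2M^{-4}\|\Pi\one\|+2^{N/2}e^{-M^4}\leq3M^{-4}\|\Pi\one\|,
\]
because $\|\Pi\one\|\geq(\psi_\Lambda,\one)\geq1$.

Write the $j$-th moment of $Y_h$ as an average over $j$ times in $W$. Two of these times are closer than $t/M$ on a fraction at most $j^2/M$ of $W^j$. Elsewhere, replace each $K_s$ by $\Pi$. For $j\leq2D$, we find that the moment is within $Cj^2N^j/M$ of $(v,\tilde V^jv)$, where $v=\Pi\one/\|\Pi\one\|$.

The polynomial $q(x)=\prod_{y\in\Sigma_h}(x-y)$ annihilates $\tilde V$, and its roots lie in $[-N,N]$. So the mean of $q(Y_h)^2$ is at most $CD^2(2N)^{2D}/M$. Let $\epsilon=\exp(-n^{1/3})$. Since $D=n^{o(1)}$, Markov's inequality shows that, uniformly in $h$,
\begin{equation}\label{atoms}
{\rm dist}(Y_h,\Sigma_h)\leq\epsilon\quad\mbox{with probability }1-o(1).
\end{equation}

On the other hand, given the clusters, $Y_h=\sum_X\pm\,h\cdot\ell^X$ with independent uniform signs. Take $h\equiv1$, and suppose that there are $m$ heavy clusters. By the Littlewood--Offord inequality of \cite{erdos}, a random signed sum with $m$ terms of size at least $\frac12$ falls in a given open interval of length $1$ with probability at most $m^{-1/2}$. If $m>4D^2$, the event in (\ref{atoms}) has thus conditional probability at most $\frac12$. This proves the first claim.

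For the second one, choose successively a heavy cluster $X_i$ which does not meet $\{y_1,\dots,y_{i-1}\}\times W$, and a site $y_i$ with $\ell^{X_i}_{y_i}\geq1/(2N)$. If this stops before step $k$, the sites already chosen, completed arbitrarily, form the set $T$.

Otherwise, the $2^k$ vectors $\sum_{i\leq k}\pm\ell^{X_i}$ are at mutual distances at least $1/N$ in the supremum norm. To see this, look at the coordinate $y_i$, where $i$ is the first index at which the signs differ. For $h$ outside a set of volume $4^{k+1}\epsilon N=o(1)$, the scalar products of these vectors with $h$ are then more than $2\epsilon$ apart. For such $h$, the event in (\ref{atoms}) has conditional probability at most $D2^{-k}\leq\frac12$. Integrating over $h$, we conclude that this case has probability $o(1)$. \fin

A point $(x,0)$ is called long if it is connected to $\Lambda\times\partial W$ inside $\Lambda\times W$. The cluster of a long point is heavy. Let ${\cal H}(T)$ be the event that every long point is connected to $T\times I$ inside $\Lambda\times I$. Set $C_D=2^{16D^2+4}$.

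\begin{lem}\label{mix}
\begin{enumerate}
\item Let $I''$ be obtained from an interval $I'$ by adding a margin of length $2\tau$ on each side. For every event ${\cal F}$ of $\Lambda\times I'$ and every $\beta$,
\[
\phi^\beta_{\Lambda,I''}[{\cal F}]\geq C_D^{-1}\phi^0_{\Lambda,I''}[{\cal F}] .
\]
\item There is a set $T$ of $k$ sites, depending only on $\omega$, such that for every $\beta$,
\[
\phi^\beta_{\Lambda,[-3\tau,3\tau]}[{\cal H}(T)]\geq M^{-1/2} .
\]
\end{enumerate}
\end{lem}

\pf Let $Z(\beta,\pi)$ be the partition function of the two margins, with the condition $\beta$ at their outer ends and $\pi$ at their inner ends. On $\Lambda\times I'$, the density of $\phi^\beta$ with respect to $\phi^0$ is proportional to $Z(\beta,\pi)/Z(0,\pi)$, where $\pi$ is the partition induced by the inner configuration.

This ratio is the mean of $2^{-\xi}$ under the conditions $(0,\pi)$, where $\xi$ is the number of clusters lost by adding the wiring $\beta$. As $\xi$ decreases with the configuration and with $\pi$, the ratio increases with $\pi$. The maximum of the density divided by its minimum is therefore at most
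\[
\frac{Z(\beta,1)Z(0,0)}{Z(\beta,0)Z(0,1)}\leq\frac{Z(1,1)Z(0,0)}{Z(1,0)Z(0,1)}
\leq\left(\frac{K_{2\tau}(+,+)\,(\one,K_{2\tau}\one)}{(+,K_{2\tau}\one)^2}\right)^2 .
\]
The first inequality is the same monotonicity, with the two ends exchanged. The second one follows from the spin representation and from $K_{2\tau}(+,-)\leq K_{2\tau}(+,+)$.

The right side equals $\big(\sum_\sigma\sqrt{\nu^0(\sigma)\nu^1(\sigma)}\big)^{-4}$, where $\nu^0$ and $\nu^1$ are the laws of $\sigma(0)$ under $\phi^0_{\Lambda,I}$ and $\phi^1_{\Lambda,I}$. By Lemmas \ref{window} and \ref{heavy}, we can couple these measures so that, with probability at least $\frac12$, they agree on $\Lambda\times W$ and the long points lie in at most $4D^2$ clusters. Give the same signs in both systems to the clusters of the other points at time $0$. In each system, all the long points have sign $+$ with probability at least $2^{-4D^2}$. Hence $\sum_\sigma\min(\nu^0(\sigma),\nu^1(\sigma))\geq2^{-4D^2-1}$, and point 1 follows.

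The event ${\cal H}(T)$ is preserved when the configuration increases outside $\Lambda\times W$. By Lemmas \ref{window} and \ref{heavy}, the union of these events over the sets $T$ of $k$ sites has probability at least $\frac12$ under each $\phi^\beta_{\Lambda,I}$. The same is then true under $\phi^0_{\Lambda,[-3\tau,3\tau]}$, and one set $T$ has probability at least $N^{-k}/2$. We conclude by point 1, since $2C_DN^k=\exp(n^{o(1)})$. \fin

The sites of this set $T$ are the pins.

\step{Step 4. The cost of reversing the pins.}

In the lower bound the pins will not flip at the same time, so we need a quantity which allows for successive flips. Set
\[
\tau_1=6M\tau,\qquad R_0=\lceil\log n\rceil,\qquad\tau_2=4(R_0+1)\tau_1=e^{\rho+o(\rho)} .
\]
The interval $I_*=[0,\tau_2]$ has a lower window $I_-=[\tau_1,2\tau_1]$ and an upper window $I_+=[\tau_2-2\tau_1,\tau_2-\tau_1]$.

Let $U$ be a graph with a set of pins $T$, and let $\zeta,\zeta'\in\{-,+\}^T$. For $y\in T$, give the label $\zeta_y$ to the points of $\{y\}\times I_-$, and the label $\zeta'_y$ to those of $\{y\}\times I_+$. Let ${\cal D}(\zeta,\zeta')$ be the decreasing event that no path in $U\times[\tau_1,\tau_2-\tau_1]$ joins two points with different labels. Define
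\begin{equation}\label{Q}
Q(U,T)=\max\prod_{i=1}^l\phi^0_{U,I_*}[{\cal D}(\zeta^{i-1},\zeta^i)] ,
\end{equation}
where the maximum is over finite sequences with $\zeta^0\equiv-$ and $\zeta^l\equiv+$. By erasing loops, we may restrict it to $l\leq2^{|T|}$. The quantity $Q$ decreases when the graph or the environment increases.

\begin{lem}\label{reverse}
$Q(\Lambda,T)\leq e^{-n+2\rho}$.
\end{lem}

\pf Take an optimal sequence, with $l\leq2^k=n^{o(1)}$. Place $l$ translates of $I_*$ so that the upper window of each is the lower window of the next one. This gives windows numbered $0,\dots,l$, and window $i$ carries the labels $\zeta^i$.

Let $\phi^1$ be the wired measure on the union of these slabs, and ${\cal D}$ the intersection of the $l$ translated events. By FKG and point 1 of Lemma \ref{mix},
\[
\phi^1[{\cal D}]\geq C_D^{-l}Q(\Lambda,T).
\]
Each window is made of $M$ intervals of length $6\tau$. By point 2 of that lemma, up to a probability $(l+1)e^{-\sqrt M}$, every window contains an interval in which the translate of ${\cal H}(T)$ occurs. Let $s_i$ be the center of such an interval in window $i$.

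Suppose that ${\cal D}$ also occurs, and that a path joins the two ends of the large slab. Each visit of this path to a level $s_i$ takes place at a long point. That point is connected to a pin inside window $i$, and we give it the label of this pin. By ${\cal D}$, the label does not depend on the choice of the pin.

Consider a portion of the path going from level $s_0$ to level $s_l$ within $\Lambda\times[s_0,s_l]$. Between two consecutive visits to the levels, it stays in some $\Lambda\times[s_{i-1},s_i]$. By ${\cal D}$ again, these two visits have the same label. But the first label is $-$ and the last one is $+$. So there is no such path, and Lemma \ref{two} gives
\[
C_D^{-l}Q(\Lambda,T)\leq l\tau_2\Delta^u_\Lambda+(l+1)e^{-\sqrt M} .
\]
This is enough, since $\Delta_\Lambda^u\leq2e^{-n}$ and $C_D^l=\exp(n^{o(1)})$. \fin

\step{Step 5. Splitting into pieces.}

Two sites $x,y$ are called close in a graph $U$ if
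\[
\phi^0_{U,I_*}\big[\{x\}\times I_*\leftrightarrow\{y\}\times I_*\big]\geq\frac1{2dNk} .
\]
A {\it piece} consists of two sites $x^-,x^+\in\Lambda$, a nonempty set of pins $T'$, and an integer $g\in[0,n]$. Its support $S$ is the set of sites of $\Lambda$ whose first coordinate lies in $[x^-_1,x^+_1]$, and we require $T'\subset S$. The piece is {\it realized} if, in the graph $S$ and the environment $\omega^\eta$:
\begin{itemize}
\item[(i)] $Q(S,T')\leq e^{-g}$;
\item[(ii)] $T'$ is connected for the relation of being close to a common site;
\item[(iii)] each of $x^-$ and $x^+$ is close to a site of $T'$.
\end{itemize}
This is an increasing event, which depends only on the environment in $S$ and on the parameters $(n,\rho,k)$.

\begin{prop}\label{pieces}
For $n$ large, there are deterministic $\rho\geq n/\log n$ and $k\geq1$ with $k\rho\leq C\delta^2n$, and deterministic pieces $(x_j^\pm,T_j,g_j)$, such that
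\[
\sum_j|T_j|=k,\qquad\sum_jg_j\geq n-4\rho,\qquad
p(n)\leq e^{\rho}\prod_j\PP[\mbox{piece $j$ is realized}] .
\]
\end{prop}

\pf Let $\omega\in{\cal A}_n$, with $u,\rho,k,T$ as above. We first work in $\omega^u$. An edge $e$ of a spanning subgraph $U$ of $\Lambda$ is idle if the $\phi^0_{U,I_*}$-probability that some bridge on $e$ is connected to $T\times I_*$ is less than $1/(2dN)$.

Let $e$ be idle, and condition on the bridges on $e$ and on their clusters. If these clusters avoid $T\times I_*$, then ${\cal D}(\zeta,\zeta')$ is decided in their complement, where the law is dominated by $\phi^0_{U\setminus e,I_*}$. Hence
\[
\phi^0_{U,I_*}[{\cal D}(\zeta,\zeta')]\geq\Big(1-\frac1{2dN}\Big)\phi^0_{U\setminus e,I_*}[{\cal D}(\zeta,\zeta')] .
\]
Starting from $\Lambda$, remove idle edges one at a time until none is left. There are at most $dN$ removals, so the final graph $U$ satisfies
\[
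Q(U,T)\leq2^{2^k}Q(\Lambda,T)\leq e^{-n+3\rho} .
\]

Let $U_j$ be the components of $U$ which meet $T$, and $T_j=T\cap U_j$. Reversing the components one after the other shows that $\prod_jQ(U_j,T_j)\leq Q(U,T)$. Let $g_j$ be the integer part of $\min(n,-\log Q(U_j,T_j))$. Then $\sum_jg_j\geq n-4\rho$. Let $x_j^-$ and $x_j^+$ be sites of $U_j$ with the smallest and the largest first coordinate.

No edge of $U_j$ is idle. So, for each of its edges, some pin of $T_j$ is close in $U_j$ to both endpoints. Since $U_j$ is connected, and each site is close to itself, (i), (ii) and (iii) hold in $U_j$. By monotonicity they hold in the support of the piece, for $\omega^\eta$, whatever the environment outside $U_j$.

The pieces are thus realized disjointly. The data $\rho$, $k$ and $(x_j^\pm,T_j,g_j)_j$ take at most $\exp(C\log^2n)\leq e^\rho/2$ values, and we fix the most likely one. The van den Berg--Kesten inequality says that the probability of disjoint occurrence is at most the product of the probabilities; see \cite{agh} for its extension to real valued coordinates. As $\PP[{\cal A}_n]\geq p(n)/2$, the result follows. \fin

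\section{Proof of the lower bound.}\label{lower}

Define
\[
\tilde p(n)=\PP\big[\bra{\sigma_0(0)\sigma_0(e^n)}_{B_{n^A}}\geq\tfrac12\big] .
\]
Since the correlation is at most $\exp(-e^n\Delta_{B_{n^A}})$, we have $\tilde p(n)\leq p(n)$.

\begin{prop}\label{subadd}
For $n$ large and $n^2\leq n'\leq e^{\sqrt n}$,
\[
-\frac{\log\tilde p(n')}{n'}\leq-\frac{\log p(n)}n+C\delta_n .
\]
\end{prop}

The proof occupies the next three subsections.

\subsection{A chain of independent pieces.}

Let $n\leq r\leq M$ be an integer. Take $r$ translates of each piece of Proposition \ref{pieces}, and arrange them in a row. The site $x^-$ of each one is placed at $x^++e_1$, where $x^+$ belongs to the previous one and $e_1$ is the first basis vector. The supports are then disjoint. The chain ${\cal U}$ is the union of the supports and of the connecting edges $\{x^+,x^++e_1\}$. It has $rk$ pins and at most $rkN$ sites.

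Fix $j_0>0$ with $\PP[J\geq j_0]>0$. Let ${\cal B}$ be the event that all the translated pieces are realized, and that $J\geq j_0$ on the connecting edges. By independence,
\begin{equation}\label{costB}
\PP[{\cal B}]\geq\big(p(n)e^{-\rho-Ck}\big)^r .
\end{equation}
Let $\hat\omega$ be obtained from $\omega^\eta$ by multiplying the field at each pin by $e^{-\rho/\delta}$. We shall prove that on ${\cal B}$, in the environment $\hat\omega$, every pin $y$ satisfies
\begin{equation}\label{long}
\bra{\sigma_y(0)\sigma_y(s)}_{\cal U}\geq\tfrac12\qquad\mbox{for }0\leq s\leq e^{rn(1-C_1\delta)} ,
\end{equation}
for a suitable constant $C_1$. The measures in the proof of (\ref{long}) are taken in $\hat\omega$. Under any of them, the cuts on the pins are dominated by independent Poisson processes of rate $2e^{-\rho/\delta}$.

\subsection{Crossing probabilities in one piece.}

\begin{lem}\label{cross}
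Let $W_1$ and $W_2$ be intervals of length $e^{4\rho}$ with disjoint interiors. Assume that their convex hull $I'$ has length at most $3e^{5\rho}$. For a realized piece $(x^\pm,T',g)$ with support $S$,
\[
\phi^0_{S,I'}[T'\times W_1\nleftrightarrow T'\times W_2]\leq\exp\big(-(1-12\delta)g+8\rho\big) .
\]
\end{lem}

\pf Say that $W_1$ comes first. Let $R=\lceil2\delta g/\rho\rceil$, so that $R\leq R_0$. The number of cuts on $T'\times I'$ is dominated by a Poisson variable of mean at most $e^{-\rho/(2\delta)}$. It exceeds $R$ with probability at most $e^{-g}$.

Suppose that there are at most $R$ such cuts, and no connection between the two sets. Divide $I'$ into zones of length $4\tau_1$, discarding the remainder, and sort the zones by their index modulo $R_0+1$. In one of the classes, no zone has a cut on a pin. In each zone of this class, give the label $-$ to the pins whose segment is connected to $T'\times W_1$, and the label $+$ to the others.

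The first zone of the class lies in $W_1$ and has all its labels $-$. The last one lies in $W_2$ and has all its labels $+$. The label of a pin can only change across a cut, so the pattern changes at most $R$ times. The centers of two consecutive zones bound a translate of $I_*$, whose two windows lie in these zones. If the patterns are $\zeta$ and $\zeta'$, the translate of ${\cal D}(\zeta,\zeta')$ occurs.

Fix the class, the positions of the changes, and the patterns. There are at most
\[
(R_0+1)^2(3e^{5\rho}2^k)^R\leq e^{\rho+6\rho R}\leq e^{7\rho+12\delta g}
\]
choices. For each of them, the events ${\cal D}$ at the changes are decreasing, and they concern slabs with disjoint interiors. The measure dominates the product of the free measures of these slabs in the environment $\omega^\eta$. By (\ref{Q}) and (i), the joint probability is at most $e^{-g}$. \fin

\subsection{Joining the pieces.}

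Two pins of the chain are called adjacent if they are close, in their supports, either to a common site or to the two ends of a connecting edge. By (ii) and (iii), this relation makes the set of all the pins connected.

Let $y,y'$ be adjacent, through sites $x,x'$ which are equal or joined by a connecting edge. Some unit subinterval of $\{x\}\times I_*$ is connected to the line of $y$ with probability at least $c/(Nk\tau_2)$. The same holds for $x'$ and $y'$. Translate the two slabs so that both unit intervals become $[0,1]$. With probability at least $c$, the lines of $x$ and $x'$ have no cut in $[0,1]$, and are joined there by a bridge if $x\neq x'$. By FKG,
\begin{equation}\label{link}
\phi^0_{{\cal U},[-\tau_2,\tau_2]}[\mbox{the lines of $y$ and $y'$ are connected}]\geq e^{-2\rho-o(\rho)} .
\end{equation}

We now work under $\phi_{\cal U}$. Divide time into windows of length $e^{4\rho}$, grouped in blocks of $\lceil e^\rho\rceil$ windows. A window is synchronized if the pins have no cut in it, and if all adjacent pins are connected inside it. In that case, all the pin segments of the window belong to one cluster.

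A window contains $e^{3\rho-o(\rho)}$ disjoint slabs of height $2\tau_2$. By (\ref{link}), a given adjacent pair fails to connect in it with probability at most $\exp(-e^{\rho-o(\rho)})$. The probability that every window of a block has a cut on some pin is at most $2^{-e^\rho}$. Since $rk=e^{o(\rho)}$, a block has no synchronized window with probability at most $\exp(-e^{\rho/2})$.

Next, fix one window in each of two consecutive blocks. The measure $\phi_{\cal U}$ dominates the product of the free measures on the supports. By Lemma \ref{cross}, the probability that no piece connects its pins between these windows is at most
\[
\exp\Big(-r\big[(1-12\delta)(n-4\rho)-8k\rho\big]\Big)\leq e^{-rn(1-C\delta)} .
\]

Sum these bounds over the blocks meeting $[0,s]$, and over the at most $4e^{2\rho}$ pairs of windows in two consecutive blocks. Recall that $rn\leq M^2=o(e^{\rho/2})$. If $C_1$ is large, then with probability $1-o(1)$ each of these blocks has a synchronized window, and the pin segments of these windows lie in a single cluster. Also, with probability $1-o(1)$, the line of $y$ has no cut in the blocks containing $0$ and $s$. This proves (\ref{long}).

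\medskip
\noindent{\bf Proof of Proposition \ref{subadd}.}
Take $r=\lceil n'/(n(1-C_1\delta))\rceil$, and translate the chain so that one pin is at the origin. Its diameter is at most $Crkn^A\leq(n')^A$, because $A\geq2$ and $n'\geq n^2$.

By (\ref{scaling}), and since autocorrelations decrease with time, (\ref{long}) also holds in the following environment: $J$ is unchanged, the fields of the chain are multiplied by $e^{-2\eta}$, and those of the pins by a further factor $e^{-\rho/\delta}$. Lemma \ref{tilt}, monotonicity in the graph and (\ref{costB}) then give
\[
\tilde p(n')\geq e^{-2ark}\,e^{-ark\rho/\delta}\,\PP[{\cal B}]\geq\big(p(n)e^{-C\delta n}\big)^r ,
\]
where we used $k\rho\leq C\delta^2n$. We conclude with (\ref{trivial}) and $rn\leq(1+C\delta)n'$. \fin

\subsection{Identifying the exponent.}

Let $n_0=n$ and $n_{i+1}=\exp(n_i^{1/3})$. For $n$ large, the intervals $[n_i^2,e^{\sqrt{n_i}}]$ cover $[n^2,\infty)$, the $i$-th one contains $n_{i+1}$, and $\delta_{n_{i+1}}\leq\delta_{n_i}/2$. Iterating Proposition \ref{subadd}, with $\tilde p\leq p$, we get
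\[
\limsup_{n'\to\infty}\ -\frac{\log\tilde p(n')}{n'}\leq-\frac{\log p(n)}n+2C\delta_n .
\]
Take the lower limit in $n$. It follows that
\begin{equation}\label{limit}
\lim_{n\to\infty}\frac{\log p(n)}n=\lim_{n\to\infty}\frac{\log\tilde p(n)}n=-\kappa_0
\end{equation}
for some $\kappa_0$. By (\ref{trivial}) and (\ref{rough}), $0<\kappa_0\leq a$. The next lemma reduces an arbitrary graph to small boxes.

\begin{lem}\label{loc}
For $n$ large and every finite $U\subset\Z^d$,
\[
\PP[\Delta_U<e^{-n}/4]\leq2|U|\,p(n) .
\]
\end{lem}

\pf Let $R=\lfloor n^A\rfloor$. Call $x$ regular if $\Delta_{B(x,R)}>e^{-n}$ and $m_x(R-1)\leq e^{-3n}$. By (P), $A\alpha\geq2$ and (\ref{trivial}), this fails with probability at most $2p(n)$.

Let $x$ be regular and $|y-x|=R$. The correlation of $\sigma_x(0)$ and $\sigma_y(s)$ in $B(x,R)$ is at most $m_x(R-1)$, and at most $\exp(-e^{-n}|s|)$. Bound it by the geometric mean of these two quantities. With $\epsilon=e^{-n}/4$, this gives
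\begin{equation}\label{kernel}
\sum_{y\in B(x,R),\,v\notin B(x,R)}\lambda J_{yv}\int_\R\bra{\sigma_x(0)\sigma_y(s)}_{B(x,R)}\,e^{\epsilon|s|}\,ds\leq CR^de^{-n/2}\leq\tfrac12 .
\end{equation}
Suppose that all the sites of $U$ are regular. For $s_0<\infty$, let $\Phi$ be the supremum over $x,y,s$ of $\bra{\sigma_x(0)\sigma_y(s)}_Ue^{\epsilon\min(|s|,s_0)}$. By (\ref{SL}) and (\ref{kernel}), $\Phi\leq1+\Phi/2$. Hence $\Phi\leq2$ for all $s_0$, and $\Delta_U\geq\epsilon$. \fin

\noindent{\bf Proof of Theorem \ref{main}.}
Lemma \ref{loc} and (\ref{limit}) give
\begin{equation}\label{moment}
\E[\Delta_U^{-s}]\leq C_s|U|\qquad\mbox{for }0\leq s<\kappa_0 .
\end{equation}
For $s>\kappa_0$, the bound $\E[\Delta_{B_{n^A}}^{-s}]\geq e^{sn}p(n)$ grows faster than any power of $n$. Thus $\kappa_0=\kappa$, and (\ref{ld}) is proved.

Let $0<\epsilon<1$. For $n=(1+\epsilon)z\log L$, Lemma \ref{loc} yields
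\[
\PP[\Delta_{B_L}<e^{-n}/4]\leq L^{-\epsilon d+o(1)} .
\]
For $n=(1-\epsilon)z\log L$, note that $B_L$ contains $L^{d-o(1)}$ disjoint translates of $B_{n^A}$. Their gaps are independent, and none is smaller than $\Delta_{B_L}$. Hence
\[
\PP[\Delta_{B_L}>e^{-n}]\leq\exp(-L^{\epsilon d-o(1)}) .
\]
The Borel--Cantelli lemma along $L=2^i$, and monotonicity in $L$, give (\ref{as}). \fin

\subsection{Autocorrelation and magnetization.}

We prove Corollary \ref{cor}. First, ${\cal C}(t)\geq\tilde p(\log t)/2=t^{-\kappa+o(1)}$. Conversely, condition on the clusters of the lines outside $B_R$. For $L>R$, this shows that
\[
\bra{\sigma_0(0)\sigma_0(t)}_{B_L}\leq m_0(R)+\bra{\sigma_0(0)\sigma_0(t)}_{B_R}\leq m_0(R)+C_s(t\Delta_{B_R})^{-s} .
\]
Take $R=\lfloor(\log t)^A\rfloor$. By (P) and (\ref{moment}), ${\cal C}(t)\leq t^{-s+o(1)}$ for all $s<\kappa$.

By GHS, the magnetization is a subadditive function of nonnegative longitudinal fields, and it lies below its linear approximation at zero field. Freezing the spins outside $B_R$, we find that the magnetization at the origin is at most
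\[
m_0(R)+\min\big(1,2h|B_R|/\Delta_{B_R}\big) .
\]
Take $R=\lfloor|\log h|^A\rfloor$. Then (\ref{moment}) gives ${\cal M}(h)\leq h^{s+o(1)}$ for all $s<\min(1,\kappa)$.

In the other direction, comparison with an isolated spin gives ${\cal M}(h)\geq h/2$ for $h\leq1$. We may also keep the field only on the segment $\{0\}\times[0,1/h]$, which lowers the magnetization. Let $Y=h\int_0^{1/h}\sigma_0(s)\,ds$, so that $|Y|\leq1$. By the Griffiths inequalities, the magnetization is at least
\[
\frac{\bra{\sigma_0(0)\sinh Y}}{\bra{\cosh Y}}\geq\frac{\bra{\sigma_0(0)Y}}{\cosh1}\geq\frac{\bra{\sigma_0(0)\sigma_0(1/h)}}{\cosh1} .
\]
Hence ${\cal M}(h)\geq c\,{\cal C}(1/h)=h^{\kappa+o(1)}$. \fin

\section{Properties of the phase and of the exponent.}\label{properties}

It remains to prove Proposition \ref{phase}. For the first point we use a multiscale argument, in the tradition of \cite{ckp,klein}. Set
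\[
s_x(R)=\sum_{y\in B(x,R),\,v\notin B(x,R)}\lambda J_{yv}\,\chi_{xy}^{B(x,R)} .
\]
By GHS, $m_x(R)\leq s_x(R)$. Let $\gamma=d+5$ and $q=d\gamma^2+2$.

\begin{lem}\label{criterion}
For every $\lambda_0$ there is $R_1$ with the following property. If $\lambda\leq\lambda_0$, and if
\begin{equation}\label{crit}
\PP[s_0(R)>R^{-q}]\leq R^{-q}
\end{equation}
for one integer $R\geq R_1$, then (P) holds.
\end{lem}

\pf We show that (\ref{crit}) implies
\begin{equation}\label{boot}
\PP[s_0(R')>e^{-R}]\leq e^{-cR}\qquad\mbox{for all integers }R^\gamma\leq R'\leq R^{\gamma^2} .
\end{equation}
Then (\ref{crit}) holds for $R^\gamma$. By induction, $\E[m_0(R')]\leq2\exp(-cR'^{\,1/\gamma^2})$ for all $R'\geq R^\gamma$, which gives (P).

Call $x\in B_{R'}$ singular if $s_x(R)>R^{-q}$. Outside an event of probability $CR'^{\,d}e^{-cR}+(CR^{-2})^R$, we have $w\leq R$ on $B_{R'+R}$, and there are no $R$ singular sites at mutual distances larger than $2R+2$. The singular sites are then covered by $R$ boxes of radius $2R+2$. By (\ref{Gsum}) and (\ref{local}),
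\[
G_{B_{R'}}(2t_R)\leq2R\big[R(4R+5)^d+|B_{R'}|(R^{-q}+e^{-R})\big]\leq CR^{d+2} .
\]
By Lemma \ref{two}, all the susceptibilities in $B_{R'}$ and in its subgraphs are at most $\exp(CR^{d+2})$.

The box $B_{R'}$ contains a shell $\{r_1\leq|x|\leq r_2\}$ of width at least $R'/(2R)$ with no singular site. Let $f(x)=\sum_{|y|=R'}\chi^{B_{R'}}_{xy}$. For $x$ in the shell with $|x|<R'-R$, inequality (\ref{SL}) gives
\[
f(x)\leq R^{-q}\max_{|x'-x|=R+1}f(x') .
\]
Starting from the middle sphere of the shell, this can be iterated $R^{d+3}/8$ times. So $f\leq\exp(-R^{d+3})$ on that sphere. Apply (\ref{SL}) once more, with the box enclosed by the sphere. We obtain
\[
s_0(R')\leq Cf(0)\leq\exp(CR^{d+2}-R^{d+3})\leq e^{-R},
\]
and (\ref{boot}) follows. \fin

\noindent{\bf Proof of point 1.}
The set of $\lambda$ satisfying (P) is an interval starting from $0$, by monotonicity. For fixed $R$, $s_0(R)$ is continuous in $\lambda$ and tends to $0$ with $\lambda$. So (\ref{crit}) holds for small $\lambda$, and the interval is not empty.

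Suppose that (P) holds at $\lambda$, and let $R=\lfloor n^A\rfloor$. By (\ref{kernel}) and (\ref{rough}), $\PP[s_0(R)>e^{-n/3}]\leq e^{-cn}$ for $n$ large. Fix such an $n$ with $e^{-n/3}$ and $e^{-cn}$ smaller than $R^{-q}/2$. By continuity, (\ref{crit}) holds in a neighborhood of $\lambda$. The interval is therefore open. \fin

\noindent{\bf Proof of point 2.}
Let $U$ be a straight path of $l$ sites. By the Jordan--Wigner transformation, $\Delta_U$ is twice the smallest singular value of the bidiagonal matrix with diagonal entries $\Gamma_x$ and off-diagonal entries $\lambda J_{xy}$; see for instance \cite{juhasz}. The corner entry of the inverse of this matrix has modulus $\prod(\lambda J)/\prod\Gamma$. With (\ref{moment}), we get for $0<s<\kappa$
\[
2^{-s}\,\E[\Gamma^{-s}]^l\,\E[(\lambda J)^s]^{l-1}\leq\E[\Delta_U^{-s}]\leq C_sl .
\]
Letting $l\to\infty$ gives $\E[(\lambda J/\Gamma)^s]\leq1$. Fatou's lemma extends this to $s=\kappa$.

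If $\Gamma$ is uniform, then $\kappa\leq a=1$ and $\E[1/\Gamma]=\infty$, so that $\kappa<1$. The last assertion follows from Corollary \ref{cor}. \fin

\end{document}
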